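# Characters and $L$-packets in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group, possibly disconnected, over a nonarchimedean local field of any characteristic. We prove that the character of every irreducible smooth complex representation of $G$ is a locally integrable function, thereby extending Harish-Chandra's regularity theorem to all local function fields. We then establish the local Langlands correspondence for $\mathrm{Sp}_{2N}$ over every such field, including those of characteristic $2$. The $L$-packets have the expected size and are characterised by a twisted character identity with $\mathrm{GL}_{2N+1}$. As a consequence, Mœglin's criterion and the Ramification Theorem of Blondel, Henniart and Stevens hold in positive characteristic. The main tool is an estimate for the average number of facets of the building fixed by a nearly singular element.

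## Introduction

**0.1.** Let $F$ be a nonarchimedean local field of residual characteristic $p$. For $p$ odd, Blondel, Henniart and Stevens [BHS] compute the Jordan blocks of a cuspidal representation of $\mathrm{Sp}_{2N}(F)$ from its type, up to unramified twists, and deduce a Ramification Theorem. Their analysis of types is valid in any characteristic. Its interpretation through Langlands parameters rests on theorems of Arthur and Mœglin, which require characteristic zero, and [BHS] leaves the other case pending.

Arthur singles out an $L$-packet by an identity between characters. In positive characteristic a more basic problem comes first: one needs to know that a character, which is defined as a distribution, is determined by its values on regular elements. We solve this problem for all reductive groups, and then prove the theorems that [BHS] needs.

**0.2.** In characteristic zero, Harish-Chandra [HC1] proved that characters are locally integrable functions, and Clozel [Cl] extended this to disconnected groups. In characteristic $p$, characters are known to be locally constant on the regular set [HC2, HL]. Integrability was treated for $\mathrm{GL}_n$ by Rodier [Ro] when $p>n$, and by Lemaire [Le] for all $p$. For more general groups, Cluckers, Gordon and Halupczok [CGH] obtained it when $p$ exceeds an unspecified bound. More recently, [AGKS] returns to cuspidal representations of $\mathrm{GL}_n$, assuming $p>n/2$ or resolution of singularities, and [Ts] derives integrability from local character expansions. To our knowledge the general case has remained open, even for symplectic groups.

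**Theorem** (3.4 Theorem). *Let $G^+$ be the group of $F$-points of a smooth linear algebraic $F$-group with reductive identity component. There is $\eta>0$ such that the character of every smooth complex representation of $G^+$ of finite length is a function in $L^{1+\eta}_{\mathrm{loc}}(G^+)$.*

There is no hypothesis on $F$, on $p$ or on the ramification of the group. In characteristic zero, exponents $1+\eta$ were obtained for connected groups in [GGH]. One consequence of the theorem is that regular semisimple orbital integrals are dense among invariant distributions in every characteristic (3.4 Corollary).

**0.3.** Harish-Chandra's proof uses the exponential map and the local integrability of $|D|^{-1/2}$, where $D$ is the Weyl discriminant. Neither is available in general: for $\mathrm{SL}_2$ in characteristic $2$ we have $|D|^{-1/2}=|\mathrm{tr}|^{-1}$, which is not locally integrable.

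We start instead from the resolutions of Schneider–Stuhler [SS] and Meyer–Solleveld [MS1]. As in [MS2], they give approximations $\theta_n$ to the character, such that $|\theta_n(g)|$ is bounded by a constant times the number of facets fixed by $g$ in a ball of radius $n$. An effective form of an argument of Howe [Ho] and Harish-Chandra [HC2] shows that $\theta_{n+1}-\theta_n$ is supported where $|D|$ is exponentially small in $n$.

The new step is to integrate over that set one facet at a time, without estimating the fixed points of any individual element. The stabiliser of a facet contains an open subgroup of a parabolic subgroup, of a size independent of the facet, and $D$ vanishes identically on no coset of a parabolic subgroup. Hence nearly singular elements form an exponentially small proportion of every stabiliser. The ball contains only polynomially many orbits of facets, so $\theta_n$ converges in $L^1$.

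**0.4.** Our second result is the theorem quoted in [BHS, 7.4], in positive characteristic.

**Theorem** (5.2 Theorem). *Suppose $F$ has characteristic $p>0$. The square-integrable representations of $\mathrm{Sp}_{2N}(F)$ are partitioned into packets $\Pi_\phi$, indexed by the discrete Langlands parameters, and characterised by a twisted character identity with $\mathrm{GL}_{2N+1}(F)$. Each packet is stable and has as many members as the centraliser of $\phi$ has characters. The formal degree conjecture holds, and the parameter of a cuspidal representation is given by its Jordan blocks.*

For $p$ odd it follows that the results of [BHS] need no hypothesis on the characteristic (5.5 Corollary).

The closest earlier work is that of Ganapathy and Varma [GV], who construct the correspondence for split classical groups under restrictions on $p$. Parameters are attached to representations by global methods in [GaL, GeL], and simple cuspidal representations are treated in [BHS2].

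Like [GV], we use the close local fields of Deligne and Kazhdan. The idea of moving a character identity between close fields goes back to Badulescu [Ba]. What allows every $p$ is a bound for the level of a representation that is uniform in the field, which we obtain from the divisibility of its formal degree by a power of $p$. The regularity theorem then shows that the character identity determines the packet.

**A remark on the inputs.** The first theorem uses no form of the Langlands correspondence. The second uses, in characteristic zero, the theorems of Arthur and Mœglin, with whatever these depend on (see [AGIKMS]), and Beuzart-Plessis's proof of the formal degree conjecture [BP]. We count the members of a packet, but we do not prove the ordinary endoscopic identities, which would label them canonically.

**Structure of the paper.** Section 1 contains the estimates on regular elements, Section 2 introduces the truncated characters, and Section 3 proves the regularity theorem. Section 4 compares characters and levels over close fields. Section 5 constructs the packets and returns to Jordan blocks.

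## Notation

We write $\mathfrak o$ for the ring of integers of $F$, $\varpi$ for a uniformizer, $\operatorname{val}$ for the valuation with $\operatorname{val}\varpi=1$, and $q$ for the cardinality of the residue field. Representations are smooth and complex. The Haar probability measure of a compact group $H$ is $e_H$.

In Sections 1–3, $\mathbf G^+$ is a smooth closed $F$-subgroup of $\mathrm{GL}_d$ with reductive identity component $\mathbf G$. Their groups of $F$-points are $G^+$ and $G$, and $\mathfrak g=\operatorname{Lie}G$. The letter $C$ denotes a positive constant, which may change from line to line and may depend on the representation. The constants $\varepsilon$ and $\kappa_i$ do not depend on the representation.

## 1. Regular elements

In this section we prove two estimates involving the discriminant. Both come from an algebraic lemma that is valid in every characteristic.

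**1.1.** Fix a component $\tilde{\mathbf G}$ of $\mathbf G^+$ with a rational point. Let $D$ be the first coefficient of $\det(T+1-\operatorname{Ad}\gamma\mid\mathfrak g)$, in increasing powers of $T$, that is not identically zero on $\tilde{\mathbf G}$. It is invariant under conjugation by $\mathbf G$. We call $\gamma$ *regular* if $D(\gamma)\ne0$, and we put
$$s(\gamma)=\max(0,\operatorname{val}D(\gamma))\in[0,\infty].$$
On the identity component, regular means regular semisimple.

**Lemma.** *Let $\mathbf P$ be a parabolic subgroup of $\mathbf G$ and let $\gamma\in\tilde{\mathbf G}$.*

(i) *If $\gamma$ is regular, then $(\operatorname{Ad}\gamma-1)\mathfrak g+\operatorname{Lie}P=\mathfrak g$.*

(ii) *The function $D$ is not identically zero on $\gamma\mathbf P$.*

Part (i) is Harish-Chandra's submersion principle.

*Proof.* We work over an algebraic closure. By [St, 7.2], $\gamma$ normalises a Borel subgroup $\mathbf B=\mathbf T\mathbf U$. Write $\gamma=u\nu$, where $u\in\mathbf U$ and $\nu$ normalises both $\mathbf B$ and $\mathbf T$. Filtering $\mathfrak g$ by the height of roots shows that $\operatorname{Ad}\gamma$ and $\operatorname{Ad}\nu$ have the same eigenvalues. The eigenvalues on $\operatorname{Lie}\mathbf T$ depend only on the component $\tilde{\mathbf G}$.

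Let $\mathfrak r$ be the sum of the root spaces. The roots in a $\nu$-orbit all have the same sign, so their sum is a non-trivial character of $\mathbf T$. Hence $\operatorname{Ad}(t\nu)-1$ is invertible on $\mathfrak r$ for generic $t\in\mathbf T$. Therefore
$$\gamma\text{ is regular}\iff\operatorname{Ad}\nu-1\text{ is invertible on }\mathfrak r,\tag{1.1}$$
and $\mathbf T\nu$ contains regular elements.

(i) By (1.1), the $\mathbf U$-conjugacy class of $\nu$ is open in $\mathbf U\nu$. It is also closed, being an orbit of a unipotent group in an affine variety. So we may assume $\gamma=\nu$. Let $\xi\in\mathfrak g^*$ vanish on the left side of (i). Then $\xi$ vanishes on $\mathfrak r$, so it is fixed by $\mathbf T$. Thus $\mathbf B\xi=\mathbf U\xi$ is closed, and so is $\mathbf G\xi$, because $\mathbf G/\mathbf B$ is complete. But $\xi$ also vanishes on the Lie algebra of a Borel subgroup of $\mathbf P$, so some cocharacter contracts it to $0$. Hence $\xi=0$.

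(ii) If $D$ vanishes on $\gamma\mathbf P$, then by conjugation invariance it vanishes on the closure of $\mathbf P\gamma\mathbf P$. A Borel subgroup $\mathbf B'\subset\mathbf P$ has a fixed point $\nu'\mathbf P$ in the image of this closure in the projective variety $\tilde{\mathbf G}/\mathbf P$. Since $\nu'^{-1}\mathbf B'\nu'\subset\mathbf P$, we may choose $\nu'$ to normalise $\mathbf B'$ and a maximal torus $\mathbf T'$ of $\mathbf B'$. Then $D$ vanishes on $\nu'\mathbf T'$, contrary to what we saw above. ∎

**1.2.** Fix a compact open subgroup $K$ of $G$ and a finite set $\mathcal P$ of parabolic subgroups of $G$. Let $\mathfrak A$ be the endomorphism ring of a $K$-stable lattice in $F^d$, and put
$$\mathfrak A_j=\varpi^j\mathfrak A,\qquad\Lambda_j=\mathfrak g\cap\mathfrak A_j,\qquad K_j=K\cap(1+\mathfrak A_j)\quad(j\ge1).$$
By the implicit function theorem, there is an integer $c\ge0$ with the following property. For $j>c$ we have $G^+\cap(1+\mathfrak A_j)=K_j$, and, for $H=G$ or $H\in\mathcal P$,
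$$(H\cap K_j)-1\ \text{ and }\ \operatorname{Lie}H\cap\mathfrak A_j\ \text{ have the same image modulo }\mathfrak A_{2j-c}.\tag{1.2}$$
We can take $c=0$ when these groups come from smooth closed subgroup schemes of $\mathrm{GL}_d$ over $\mathfrak o$ and $K=G^+\cap(\text{the integral points of }\mathbf G)$ contains $G^+\cap(1+\mathfrak A_1)$.

For $\gamma\in G^+$, let $b(\gamma)$ be the least $b\ge0$ such that $\gamma\mathfrak A\gamma^{-1}\subset\mathfrak A_{-b}$. Let $t(\gamma)\in[0,\infty]$ be the least integer $t\ge0$ such that
$$\Lambda_t\subset(\operatorname{Ad}\delta-1)\Lambda_0+(\operatorname{Lie}P\cap\Lambda_0)\tag{1.3}$$
for every $K$-conjugate $\delta$ of $\gamma$ and every $P\in\mathcal P$.

**Lemma.** *There is $\kappa_1$ such that $t(\gamma)\le\kappa_1s(\gamma)+C$ for $\gamma$ in any given compact subset of $\tilde{\mathbf G}(F)$.*

*Proof.* Consider the linear map
$$\mathfrak g\oplus\operatorname{Lie}P\to\mathfrak g,\qquad(Y,Z)\mapsto(\operatorname{Ad}\delta-1)Y+Z.\tag{1.4}$$
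Its maximal minors are regular functions of $\delta\in\tilde{\mathbf G}$. By 1.1 Lemma (i) and the Nullstellensatz, some power $D^{\kappa_1}$ lies in the ideal they generate. So, for $\delta$ in a compact set, one of them has valuation at most $\kappa_1s(\delta)+C$. Cramer's rule gives the result. ∎

**1.3.** The second estimate says that nearly singular elements are rare in any set that is invariant under a fixed piece of a parabolic subgroup.

**Proposition.** *There is $\varepsilon>0$ with the following property. Let $\Omega\subset\tilde{\mathbf G}(F)$ be compact and let $e\ge1$. There is $C$ such that*
$$\operatorname{vol}\{\gamma\in Y: s(\gamma)\ge m\}\le Cq^{-\varepsilon m}\operatorname{vol}(Y)$$
*for every real $m$, and every measurable $Y\subset\Omega$ that is right invariant under $P\cap K_e$ for some $P\in\mathcal P$.*

*Proof.* By 1.1 Lemma (ii), the function $h\mapsto D(\gamma h)$ on $\mathbf P$ vanishes to finite order at $1$, for every geometric point $\gamma$. The set of $\gamma$ for which this order is at least $k$ is Zariski closed. By noetherianity, the order is therefore bounded by some $k\ge1$. We put $\varepsilon=1/k$.

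By Fubini's theorem it is enough to show, uniformly in $\gamma\in\Omega$, that
$$\operatorname{vol}\{h\in P\cap K_e:|D(\gamma h)|\le q^{-m}\}\le Cq^{-\varepsilon m}\qquad(m\ge1).$$
By compactness, we may work near a point $(\gamma_0,h_0)$. Choose analytic coordinates $z_1,\dots,z_l$ on $P$, centred at $h_0$. After a linear change of coordinates, $D(\gamma_0h)$ vanishes to order at most $k$ along the $z_l$-axis. By Weierstrass preparation, $D(\gamma h)$ is then, near $(\gamma_0,h_0)$, a unit times a monic polynomial in $z_l$ of degree at most $k$, with coefficients analytic in the other variables.

Where a monic polynomial of degree $k'\ge1$ has absolute value at most $\rho$, its argument lies within $\rho^{1/k'}$ of a root. Such arguments in $F$ are covered by $k'$ balls of radius $\rho^{1/k'}$. The estimate follows. ∎

In particular, the non-regular elements have measure zero.

## 2. Truncated characters

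In this section we approximate the character by the characters of finite-dimensional subspaces attached to balls in the building. We also determine how large the ball must be for the approximation to be exact at a given regular element.

**2.1.** We keep the notation of paragraph 1.2.

**Proposition.** *Let $(\pi,V)$ be an admissible representation of $G^+$. Suppose $V$ is spanned by the $K$-translates of the spaces $V^{P\cap K_e}$, for $P\in\mathcal P$, where $e\ge1$. Let $\gamma\in G^+$ have $t(\gamma)<\infty$, and put*
$$T_\gamma=\int_K\pi(k\gamma k^{-1})\,de_K(k),\qquad n(\gamma)=2b(\gamma)+2t(\gamma)+c+e+1.$$
*Then $T_\gamma V\subset V^{K_{n(\gamma)}}$. Consequently $\operatorname{tr}\pi(\gamma e_{K_n})=\operatorname{tr}T_\gamma$ for all $n\ge n(\gamma)$.*

*Proof.* Let $W_j$ be the kernel of $e_{K_j}$ on $V^{K_{j+1}}$. The operator $T_\gamma$ commutes with $K$, and we must show that it vanishes on $W_j$ for $j\ge n(\gamma)$.

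Write $b=b(\gamma)$ and $t=t(\gamma)$, and put $l=j-b-t$. Then $l>c$, $l\ge e$ and $2l-c\ge j+1$. By (1.2), the map $u\mapsto u-1$ identifies $K_l/K_{j+1}$ with the abelian group $\Lambda_l/\Lambda_{j+1}$.

By hypothesis, $W_j$ is spanned by $K$-translates of eigenvectors $v$ for $K_l$ whose eigencharacter $\chi$ is trivial on $P\cap K_l$, for some $P\in\mathcal P$. Such a $\chi$ is non-trivial on $K_j$.

Suppose $T_\gamma v\ne0$. This vector also has eigencharacter $\chi$. Writing $e_\chi$ for the projector onto the $\chi$-eigenspace, we get $e_\chi\pi(\delta)e_\chi\ne0$ for some $K$-conjugate $\delta$ of $\gamma$. Hence $\chi(\delta u\delta^{-1})=\chi(u)$ for $u\in K_{l+b}$. If $u-1\equiv Y\in\Lambda_{l+b}$ modulo $\mathfrak A_{2l+2b-c}$, then $\delta u\delta^{-1}-1\equiv\operatorname{Ad}(\delta)Y$ modulo $\mathfrak A_{j+1}$. So $\chi$, viewed on $\Lambda_l$, is trivial on
$$(\operatorname{Ad}\delta-1)\Lambda_{l+b}+(\operatorname{Lie}P\cap\Lambda_{l+b}).$$
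By (1.3) this group contains $\Lambda_{l+b+t}=\Lambda_j$, which is a contradiction.

The last assertion holds because $e_{K_n}$ commutes with $K$. ∎

We write $\Theta_\pi(\gamma)=\operatorname{tr}T_\gamma$. By 1.2 Lemma, $n(\gamma)$ is locally bounded on the regular set. So $\Theta_\pi$ is locally constant on that set and represents the character there.

**2.2.** Let $X$ be the reduced building of $G$, of dimension $r$; the group $G^+$ acts on it. We refer to [KP] for Bruhat–Tits theory. Let $A$ be the apartment of a maximal split torus $S$, and let $x$ be the barycentre of a facet of $A$. From now on $K$ is the maximal compact subgroup of the stabiliser of $x$ in $G$, and $\mathcal P$ is the set of minimal parabolic subgroups containing $S$. Every facet of $X$ is $K$-conjugate to a facet of $A$.

Let $(\pi,V)$ be a representation of $G^+$ of finite length. For an integer $f\ge0$, the Moy–Prasad group $G_{y,f+}$ depends only on the facet $\sigma$ containing $y$, and we denote it by $H_y$ or $H_\sigma$. We fix $f$ so large that $V=\sum_yV^{H_y}$, where $y$ runs over the vertices.

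For $y\in A$, the group $H_y$ is the product of the affine root groups $U_\psi$ with $\psi(y)>f$ and of a subgroup of the centraliser of $S$ that does not depend on $y$. It has an Iwahori decomposition for each pair of opposite parabolic subgroups containing $S$. These are the groups used in [SS]; see also [Vi].

For $n\ge1$, let $\Sigma_n$ be the fixed point set of $G_{x,n}$ in $X$. It is a convex subcomplex, stable under the stabiliser of $x$ in $G^+$. A point $y\in A$ lies in $\Sigma_n$ if $|a(y-x)|\le n$ for all roots $a$, and only if $|a(y-x)|\le n+C$ for all $a$. So $\Sigma_n\cap A$ has at most $Cn^r$ facets, and $\Sigma_n$ has at most $Cq^{\kappa_2n}$ facets, for some $\kappa_2>0$. Put
$$V_n=\sum_{y\text{ vertex of }\Sigma_n}V^{H_y}.$$

We use the following theorem of Meyer and Solleveld [MS1, Theorem 2.4], which holds in any characteristic: *the cellular chain complex of the convex subcomplex $\Sigma_n$, with coefficients $\sigma\mapsto V^{H_\sigma}$, is a resolution of $V_n$.* For $g\in G^+$ fixing $x$, it gives
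$$\theta_n(g):=\operatorname{tr}(g\mid V_n)=\sum_{\sigma\subset\Sigma_n,\ g\sigma=\sigma}\pm\operatorname{tr}(g\mid V^{H_\sigma}).\tag{2.1}$$

**2.3.** We next compare these spaces with the congruence filtration.

**Lemma.** (i) *There is $e\ge1$ such that, for every facet $\sigma$ of $A$, the group $H_\sigma$ contains $P\cap K_e$ for some $P\in\mathcal P$. In particular, 2.1 Proposition applies to $V$.*

(ii) *There is $\kappa_3$ such that $V^{K_j}\subset V_n$ whenever $n\ge\kappa_3j+C$.*

*Proof.* (i) Choose $e$ with $K_e\subset H_x$. Given $y\in\sigma$, choose $P$ whose roots are non-negative on $y-x$. Then $P\cap H_x\subset H_y$.

(ii) Conjugation by $a^\vee(\varpi)$ contracts the root group of $a$ at an exponential rate, and shifts its filtration by a constant. So there is $j'\ge0$, bounded by a linear function of $j$ with slope independent of $\pi$, such that $U_\psi\subset K_j$ whenever $\psi(x)\ge j'$.

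Let $y$ be a vertex of $A$, and choose positive roots so that $y-x$ is dominant. For each simple root $a$, fix a translation $\omega_a$ of $A$, induced by an element of $S$, which is positive on $a$ and zero on the other simple roots. For each $a$ with $a(y-x)\ge j'$, subtract from $y$ the largest multiple of $\omega_a$ that preserves this inequality. We obtain a vertex $y'=y-\mu$, with $\mu$ dominant, such that $0\le a(y'-x)\le j'+C$ for all simple $a$. Thus $y'\in\Sigma_n$ for $n\ge\kappa_3j+C$, with a suitable $\kappa_3$.

Take the Iwahori decomposition of $H_{y'}$ defined by $\mu$. A root that is positive on $\mu$ is at least $j'$ on $y'-x$. So the unipotent factor built from the roots negative on $\mu$ lies in $K_j$. The other two factors lie in $H_y$. Hence $e_{K_j}v=e_{K_j}e_{H_{y'}}v$ for $v\in V^{H_y}$, and therefore
$$e_{K_j}V^{H_y}\subset e_{K_j}V_n\subset V_n.$$
Since $K$ normalises $K_j$ and preserves $V_n$, the same holds for every vertex $y$ of $X$. Summing over $y$ proves (ii). ∎

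**Corollary.** *Let $\gamma_0\in G^+$ fix $x$, and put $\Omega=\gamma_0K$. There is $\kappa_4>0$ such that $\theta_n(g)=\Theta_\pi(g)$ for all $g\in\Omega$ and $n\ge\kappa_4s(g)+C$.*

*Proof.* The space $V_n$ is stable under $K$ and $g$, so $\theta_n(g)=\operatorname{tr}(T_g\mid V_n)$. This equals $\operatorname{tr}T_g$ once $V_n$ contains the image of $T_g$. Now apply 2.1 Proposition, 1.2 Lemma and part (ii) above. ∎

## 3. The regularity theorem

In this section we prove integrability, first near elements that fix a point of $X$, and then near all other elements by passing to a Jacquet module.

**3.1.** Let $\Omega=\gamma_0K$ be as in 2.3 Corollary. As $\gamma_0$ normalises $K$, the set $\Omega$ is stable under conjugation by $K$. Let $N_n(g)$ be the number of facets of $\Sigma_n$ stabilised by $g$.

**Lemma.** *For all $n\ge1$ and all real $m$,*
$$\int_{\{g\in\Omega\,:\,s(g)\ge m\}}N_n(g)\,dg\le Cn^rq^{-\varepsilon m}.$$

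*Proof.* For a facet $\sigma$, let $\Omega_\sigma$ and $K_\sigma$ be the sets of elements of $\Omega$ and of $K$ that stabilise it. Then $\Omega_\sigma$ is either empty or a coset $gK_\sigma$. If $\sigma\subset A$, then $K_\sigma$ contains $P\cap K_e$ for some $P\in\mathcal P$, by 2.3 Lemma (i). So 1.3 Proposition gives
$$\operatorname{vol}\{g\in\Omega_\sigma:s(g)\ge m\}\le Cq^{-\varepsilon m}\operatorname{vol}(K_\sigma),$$
with $C$ independent of $\sigma$. The left side is constant on the $K$-orbit of $\sigma$, which has $[K:K_\sigma]$ elements. Each orbit therefore contributes at most $Cq^{-\varepsilon m}\operatorname{vol}(K)$ to the integral. Every orbit meets $A$, so there are at most $Cn^r$ of them. ∎

**3.2. Proposition.** *If $0\le\eta<\varepsilon/(\kappa_2\kappa_4)$, then the restriction to $\Omega$ of the character of $\pi$ is a function in $L^{1+\eta}(\Omega)$.*

*Proof.* We first bound the terms of (2.1). The spaces $V^{H_\sigma}$ have bounded dimension. There are an integer $k\ge1$ and an element $z$ of the centre of $G$ such that $g^k\in zK$ for all $g\in\Omega$. As $z$ has finitely many eigenvalues on $V$, the eigenvalues of $g\in\Omega_\sigma$ on $V^{H_\sigma}$ are bounded independently of $g$ and $\sigma$. Hence
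$$|\theta_n|\le CN_n\le Cq^{\kappa_2n}\quad\text{on }\Omega.$$

By 2.3 Corollary, $\theta_{n+1}-\theta_n$ vanishes outside the set where $s\ge(n-C)/\kappa_4$. So 3.1 Lemma gives
$$\int_\Omega|\theta_{n+1}-\theta_n|^{1+\eta}\le C\,q^{\eta\kappa_2n}\,n^r\,q^{-\varepsilon n/\kappa_4}.$$
The right side decays exponentially, so $(\theta_n)$ converges in $L^{1+\eta}(\Omega)$.

Let $\varphi$ be a locally constant function on $\Omega$. For $n$ large, the image of $\pi(\varphi)$ lies in $V_n$, and then $\operatorname{tr}\pi(\varphi)=\int\varphi\,\theta_n$. The limit therefore represents the character. ∎

**3.3.** Now let $g\in G^+$ have no fixed point in $X$. We follow the descent of Deligne [De1] and Casselman [Ca], taking care to work with distributions.

The element $g$ translates a geodesic line [BH, II.6], which we may assume lies in $A$. Let $y$ be a point of this line, and write $gy=y+\lambda$. The two ends of the line define opposite parabolic subgroups $MU$ and $MU^-$, both normalised by $g$. We take $U$ to be the radical whose roots are negative on $\lambda$.

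A power of $g$ lies in $M$. So $g$ and $M$ generate a group $M^+$ of the kind we are considering, and $g$ fixes a point of the reduced building of $M$. The unnormalised Jacquet module $\pi_U$ is a representation of $M^+$ of finite length.

Put $J_n=G_{y,n+}$ and $J=J_0$. Write $J_n=J_n^-J_n^0J_n^+$ and $J=J^-J^0J^+$ for their Iwahori decompositions with respect to $U^-$, $M$ and $U$. Every $h\in gJ^0$ normalises $J_n^0$ and satisfies
$$hJ_n^+h^{-1}\subset J_n^+,\qquad h^{-1}J_n^-h\subset J_n^-.$$
Moreover $h$ contracts $U$, and $h^{-1}$ contracts $U^-$.

**Lemma.** *Let $\varphi$ be a function on $JgJ$ that is invariant under conjugation by $J$ and under right translation by some $J_n$. Then $\varphi$ has the same mean value on $JgJ$ as on $gJ^0$.*

*Proof.* Let $\alpha_i$, $\beta_i$ and $\nu$ be the Haar probability measures of $g^iJ^+g^{-i}$, $g^{-i}J^-g^i$ and $J^0$. Write $\langle\mu\rangle=\int\varphi\,d\mu$. In a convolution product, a factor supported in $J$ may be moved from one end to the other without changing this number. In particular, the mean on $JgJ$ is $\langle g\alpha_0\nu\beta_0\rangle$.

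Both $\alpha_i\nu\beta_0$ and $\nu\beta_0\alpha_i$ equal the Haar probability measure of $J\cap g^iJg^{-i}$. Thus
$$\langle g\alpha_i\nu\beta_0\rangle=\langle\alpha_{i+1}g\nu\beta_0\rangle=\langle g\nu\beta_0\alpha_{i+1}\rangle=\langle g\alpha_{i+1}\nu\beta_0\rangle.$$
For large $i$, the measure $\alpha_i$ is supported in $J_n$ and can be omitted. Similarly,
$$\langle g\nu\beta_i\rangle=\langle\beta_ig\nu\rangle=\langle g\nu\beta_{i+1}\rangle,$$
and this equals $\langle g\nu\rangle$ for large $i$. ∎

**Proposition.** *If the character of $\pi_U$ is in $L^{1+\eta}(gJ^0)$, then the character of $\pi$ is in $L^{1+\eta}(JgJ)$.*

*Proof.* Put $\Theta_n(h)=\operatorname{tr}\pi(he_{J_n})$ for $h\in JgJ$. This function is invariant under conjugation by $J$ and under right translation by $J_n$.

Let $h\in gJ^0$. By Jacquet's lemma, $V^{J_n}\to(V_U)^{J_n^0}$ is surjective. This map carries the operator $e_{J_n}\pi(h)$ to $\pi_U(h)$. On its kernel the operator is nilpotent, since
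$$(e_{J_n}\pi(h))^iv=\pi(h)^i\,e_{h^{-i}J_n^+h^i}\,v\qquad(v\in V^{J_n})$$
and the groups $h^{-i}J_n^+h^i$ exhaust $U$. Hence $\Theta_n(h)=\operatorname{tr}\pi_U(he_{J_n^0})$, which is the mean of the character of $\pi_U$ on $hJ_n^0$.

By hypothesis, these means converge in $L^{1+\eta}(gJ^0)$. Applying the Lemma to $|\Theta_n-\Theta_{n'}|^{1+\eta}$ shows that $(\Theta_n)$ is a Cauchy sequence in $L^{1+\eta}(JgJ)$. Its limit represents the character, because $\operatorname{tr}\pi(\varphi)=\int\varphi\,\Theta_n$ whenever $\varphi$ is right $J_n$-invariant. ∎

**3.4. Theorem.** *There is $\eta>0$, depending only on $\mathbf G^+$, such that, for every representation $\pi$ of $G^+$ of finite length, the function $\Theta_\pi$ lies in $L^{1+\eta}_{\mathrm{loc}}(G^+)$ and*
$$\operatorname{tr}\pi(\varphi)=\int_{G^+}\varphi(g)\Theta_\pi(g)\,dg\qquad(\varphi\in C_c^\infty(G^+)).$$

*Proof.* An element that fixes a point of $X$ fixes the barycentre of a facet, and 3.2 Proposition applies to a neighbourhood of it. For any other element we apply 3.2 Proposition to $M^+$, and then 3.3 Proposition. Up to conjugacy, only finitely many components, barycentres and groups $M^+$ occur, so one $\eta$ serves for all of them. The resulting function agrees with $\Theta_\pi$ on the regular set, whose complement has measure zero. ∎

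The next statement is Kazhdan's density theorem [Ka1], now in any characteristic.

**Corollary.** (i) *The characters of inequivalent irreducible representations of $G$ are linearly independent as functions on the regular set.*

(ii) *If all regular semisimple orbital integrals of $\varphi\in C_c^\infty(G)$ vanish, then every invariant distribution vanishes on $\varphi$.*

*Proof.* Part (i) follows from the linear independence of characters as distributions. For (ii), the Theorem and the Weyl integration formula give $\operatorname{tr}\pi(\varphi)=0$ for all irreducible $\pi$. The spectral density theorem, proved in any characteristic in [HL], says that such a function is killed by all invariant distributions. ∎

## 4. Close local fields

In this section we compare character values over close fields, and we bound the level of a square-integrable representation uniformly in the field. From now on $F=k((\varpi))$. Let $F_i$ be the field obtained by adjoining an $i$-th root $\varpi_i$ of $p$ to the fraction field of the Witt ring of $k$. Its ring of integers satisfies $\mathfrak o_i/\varpi_i^i\simeq\mathfrak o/\varpi^i$.

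**4.1.** Let $\mathbf H$ be a general linear or symplectic group over $\mathbb Z$. Let $K=\mathbf H(\mathfrak o)$, with principal congruence subgroups $K_m$; we use the same letters over $F_i$. An irreducible representation has *level at most $m$* if it has a non-zero $K_m$-fixed vector. Haar measures give volume $1$ to an Iwahori subgroup. We use the following known results.

(K) [Ka2, Ga] Fix $m$. For large $i$, matching the double cosets $K_mk_1\varpi^\lambda k_2K_m$, with $k_1,k_2\in K$ taken modulo $\varpi^m$, is an isomorphism between the Hecke algebras of level $m$ over $F$ and over $F_i$. It gives a bijection $\pi\mapsto\pi_i$ on irreducible representations of level at most $m$, which preserves cuspidality, square-integrability and formal degrees. For given inducing data, it commutes with parabolic induction when $i$ is large.

(D) [De2] The quotients of the Weil groups of $F$ and $F_i$ by the $i$-th upper ramification subgroups are isomorphic. A Langlands parameter $\phi$ over $F$ therefore gives a parameter $\phi_i$ over $F_i$ for large $i$, with the same conductors and $L$-factors.

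(L) [ABPS, Ga] If a representation $\tau$ of $\mathrm{GL}_n(F)$ has parameter $\phi$, then $\tau_i$ has parameter $\phi_i$ for large $i$.

Let $\theta(g)={}^tg^{-1}$. The isomorphism in (K) for $\mathrm{GL}_n$ commutes with $\theta$. It thus also matches the extensions of $\tau$ and of $\tau_i$ to $\mathrm{GL}_n\rtimes\langle\theta\rangle$.

**4.2.** We say that a sequence $x_i\in F_i$ *converges* to $x\in F$ if there is $b$ with the following property: for every $j$ and all large $i$, the elements $\varpi_i^bx_i$ and $\varpi^bx$ are integral and correspond modulo $\varpi^j$.

Germs of convergent sequences form a local ring with residue field $F$. This ring is henselian, by Newton's lemma applied in each $F_i$. Hence *every $F$-point of a smooth $\mathbb Z$-scheme is a limit of $F_i$-points.*

If $g_i\to g$ in $\mathbf H$, then $K_mg_iK_m$ and $K_mgK_m$ correspond under (K) for large $i$. Indeed, write $g=k_1\varpi^\lambda k_2$, and take $k_{1,i}\to k_1$ and $k_{2,i}\to k_2$. Then $g_i(k_{1,i}\varpi_i^\lambda k_{2,i})^{-1}$ converges to $1$.

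**Proposition.** *Let $\pi$ be an irreducible representation of $\mathrm{Sp}_{2N}(F)$, or an extension to $\mathrm{GL}_n(F)\rtimes\langle\theta\rangle$ of an irreducible representation of $\mathrm{GL}_n(F)$. If regular elements $\gamma_i$ converge to a regular element $\gamma$, then $\Theta_{\pi_i}(\gamma_i)=\Theta_\pi(\gamma)$ for large $i$.*

*Proof.* We embed $\mathrm{GL}_n\rtimes\langle\theta\rangle$ in $\mathrm{GL}_{2n}$ by $g\mapsto\operatorname{diag}(g,\theta(g))$, letting $\theta$ exchange the two blocks. We apply 2.1 Proposition over each field, with $K=\mathbf H(\mathfrak o)$ and with $\mathcal P$ consisting of the standard Borel subgroup. We can take $c=0$. If $\pi$ has level at most $m$, the Cartan decomposition shows that we can take $e=m$.

The integers $b(\gamma_i)$ are bounded, and we claim that the $t(\gamma_i)$ are bounded too. If not, there are $k_i\in\mathbf H(\mathfrak o_i)$ such that, along a subsequence, all maximal minors of (1.4) at $k_i\gamma_ik_i^{-1}$ converge to $0$. Along a further subsequence, $k_i$ converges to some $k\in K$. Then all these minors vanish at $k\gamma k^{-1}$, contrary to 1.1 Lemma (i).

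So there is a single $n'$ such that $\Theta_\pi(\gamma)$ and $\Theta_{\pi_i}(\gamma_i)$ are the traces of $e_{K_{n'}}\gamma e_{K_{n'}}$ and $e_{K_{n'}}\gamma_ie_{K_{n'}}$ respectively. For large $i$ these two elements correspond under (K). ∎

**4.3.** We write $\deg(\pi)$ for the formal degree of a square-integrable representation.

**Proposition.** *There is $c_1>0$, depending only on $q$ and $N$, with the following property. Let $E$ be a local field of characteristic zero with residue field of $q$ elements, and let $(\pi,V)$ be an irreducible square-integrable representation of $\mathrm{Sp}_{2N}(E)$. If $V^{K_{2j}}=0$, with $j\ge1$, then $\deg(\pi)\ge c_1q^{j/2}$.*

*Proof.* In this proof, $\varpi$ and $\mathfrak o$ refer to $E$. Let $\rho$ be an irreducible constituent of $V$ restricted to $K_1$. It is non-trivial on $K_{2j}$.

The group is simply connected, and $a^\vee(1+yz)$ lies in the group generated by $U_a(\varpi^j\mathfrak o)$ and $U_{-a}(\varpi^j\mathfrak o)$ for all $y,z\in\varpi^j\mathfrak o$. So $K_{2j}$ lies in the group generated by all the $U_a(\varpi^j\mathfrak o)$. Hence, for some root $a$, the representation $\rho$ contains a character of $U_a(\varpi\mathfrak o)$ that is non-trivial on $U_a(\varpi^j\mathfrak o)$.

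If $a^\vee(u)$ fixes this character, with $u\in1+\varpi\mathfrak o$, then $\operatorname{val}(u^2-1)\ge j$. So one of $u\pm1$ has valuation at least $j/2$. The orbit of the character therefore has at least $\frac12q^{j/2-1}$ elements. As $\dim\rho$ is a power of $p$, it is divisible by the least power $Q$ of $p$ that is at least $\frac12q^{j/2-1}$.

By [SS, III.4], for $f$ large,
$$\deg(\pi)=\sum_\sigma(-1)^{\dim\sigma}\,\frac{\dim V^{H_\sigma}}{[G_\sigma:I]},$$
where $\sigma$ runs over the faces of the standard alcove, $G_\sigma$ is the stabiliser of $\sigma$, and $I$ is the Iwahori subgroup. Each $V^{H_\sigma}$ is stable under $K_1\subset I$, so its dimension is divisible by $Q$. The product $B$ of the indices $[G_\sigma:I]$ depends only on $q$ and $N$. Thus $B\deg(\pi)$ is a positive integer divisible by $Q$, and $\deg(\pi)\ge Q/B$. ∎

## 5. Langlands correspondence and ramification

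In this final section $G=\mathrm{Sp}_{2N}$. We construct its $L$-packets in positive characteristic and then apply them to the results of [BHS].

**5.1.** Let $E$ be any nonarchimedean local field. A *discrete parameter* is a conjugacy class of homomorphisms $\phi:W_E\times\mathrm{SL}_2(\mathbb C)\to\mathrm{SO}_{2N+1}(\mathbb C)$ whose underlying representation is a sum of inequivalent irreducible orthogonal representations $\sigma\otimes\mathrm{St}_m$. Its centraliser $\mathscr S_\phi$ is a finite abelian group. We write $\tau_\phi$ for the self-dual representation of $\mathrm{GL}_{2N+1}(E)$ with parameter $\phi$. It has two extensions to $\mathrm{GL}_{2N+1}(E)\rtimes\langle\theta\rangle$.

We call $\gamma\in G(E)$ a *norm* of $\delta\in\mathrm{GL}_{2N+1}(E)\theta$ if
$$\det(T-\delta^2)=(T-1)\det(T-\gamma)\tag{5.1}$$
and this polynomial has simple roots. Both elements are then regular; for $\delta$ this follows from (1.1), since $\operatorname{Ad}\nu^2-1$ is invertible on $\mathfrak r$.

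Every regular $\gamma$ is a norm. Indeed, let $J$ be the matrix of the alternating form, and put $g_0=(1-\gamma)^{-1}J^{-1}$. Then ${}^tg_0=\gamma g_0$, so $\delta=\operatorname{diag}(g_0,1)\theta$ has square $\operatorname{diag}(\gamma^{-1},1)$.

For cuspidal representations $\pi$ of $G(E)$ and $\rho$ of a general linear group, with $\rho$ self-dual, let $s_\pi(\rho)\ge0$ be the real point at which $\rho|\det|^s\rtimes\pi$ reduces. As in [BHS], $\operatorname{Jord}(\pi)$ is the set of pairs $(\rho,m)$, with $m\ge1$, such that $2s_\pi(\rho)-1-m$ is an even non-negative integer.

When $E$ has characteristic zero, the irreducible square-integrable representations of $G(E)$ are partitioned into finite sets $\Pi_\phi$, indexed by the discrete parameters, with the following properties.

(a) For one of the two extensions $\tau_\phi^+$ of $\tau_\phi$, we have
$$\sum_{\pi\in\Pi_\phi}\Theta_\pi(\gamma)=\Theta_{\tau_\phi^+}(\delta)\qquad\text{whenever $\gamma$ is a norm of $\delta$.}$$

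(b) The set $\Pi_\phi$ has $|\mathscr S_\phi|$ elements. It has a cuspidal member if and only if $\phi$ contains $\sigma\otimes\mathrm{St}_{m-2}$ whenever it contains $\sigma\otimes\mathrm{St}_m$ with $m>2$. In that case, the number of cuspidal members is the number of alternating characters of $\mathscr S_\phi$.

(c) If $\pi\in\Pi_\phi$ is cuspidal, then $\phi=\bigoplus_{(\rho,m)\in\operatorname{Jord}(\pi)}\sigma_\rho\otimes\mathrm{St}_m$, where $\sigma_\rho$ is the parameter of $\rho$.

(d) For $\pi\in\Pi_\phi$ we have
$$\deg(\pi)=\frac{c_0}{|\mathscr S_\phi|}\;q^{a(\operatorname{Ad}\phi)/2}\left|\frac{L(1,\operatorname{Ad}\phi)}{L(0,\operatorname{Ad}\phi)}\right|,$$
where $a$ is the Artin conductor and $c_0>0$ depends only on $q$ and $N$.

The partition, the size of the packets and (a) are [Ar, Theorems 1.5.1 and 2.2.1]. We have written (a) pointwise, as in [Oi]; for this endoscopic datum the transfer factor is $1$ and the two Weyl discriminants agree. The rest of (b), together with (c), is due to Mœglin [Mo1, Mo2]; see [BHS, 0.5 and 7.4]. Property (d) is the conjecture of [HII], proved in [BP].

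**5.2. Theorem.** *Let $F$ have characteristic $p>0$. For each discrete parameter $\phi$, there is a unique finite set $\Pi_\phi$ of irreducible representations of $G(F)$ satisfying* (a). *These sets partition the irreducible square-integrable representations, and they satisfy* (b), (c) *and* (d). *The distribution $\sum_{\pi\in\Pi_\phi}\operatorname{tr}\pi$ is stable: it is a locally integrable function that is constant on regular stable conjugacy classes.*

**5.3.** *Proof.* We proceed in four steps.

*Uniqueness and stability.* Since every regular $\gamma$ is a norm, (a) determines $\sum\Theta_\pi$ on the regular set up to a global sign. By 3.4 Corollary (i), this determines the set $\Pi_\phi$. Also, (a) shows that the sum depends only on the characteristic polynomial of $\gamma$. Together with 3.4 Theorem, this gives stability.

*Existence.* Fix $\phi$. For large $i$, the parameter $\phi_i$ is discrete. By (d) and (D), all members of $\Pi_{\phi_i}$ have a formal degree $d_\phi$ that is independent of $i$. By 4.3 Proposition, they have level at most $m$, for some $m$ independent of $i$.

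By (K), for large $i$ the packet $\Pi_{\phi_i}$ comes from a set $\Pi^{(i)}$ of square-integrable representations of $G(F)$, of level at most $m$ and formal degree $d_\phi$. There are only finitely many such representations, since the Plancherel formula gives
$$\sum_\pi\deg(\pi)\dim\pi^{K_m}\le\operatorname{vol}(K_m)^{-1}.$$
Let $\Pi$ be a set that equals $\Pi^{(i)}$ for infinitely many $i$. By (L), there is an extension $\tau^+$ of $\tau_\phi$ that corresponds to $\tau_{\phi_i}^+$ for infinitely many of these $i$. We claim that $\Pi$ and $\tau^+$ satisfy (a).

Let $\mathbf Y$ be the $\mathbb Z$-scheme of pairs $(\delta,\gamma)$ satisfying (5.1), with invertible discriminant. We check that it is smooth. If $\delta=g\theta$, then $\delta^2=g\,{}^tg^{-1}$ has determinant $1$ and is conjugate to its inverse transpose. So, over $\mathbb Z$, its characteristic polynomial is $T-1$ times a monic palindromic polynomial of degree $2N$. Such palindromic polynomials form an affine space $\mathbb A^N$.

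The characteristic polynomial map $G\to\mathbb A^N$ is smooth at elements with distinct eigenvalues $x_j^{\pm1}$, in every characteristic. Indeed, on a maximal torus its Jacobian is, up to a unit,
$$\prod_j(1-x_j^{-2})\prod_{j<l}(x_j+x_j^{-1}-x_l-x_l^{-1}).$$
Thus $\mathbf Y$ is smooth over $\mathrm{GL}_{2N+1}\theta$, and hence over $\mathbb Z$.

By paragraph 4.2, any $(\delta,\gamma)\in\mathbf Y(F)$ is a limit of points $(\delta_i,\gamma_i)\in\mathbf Y(F_i)$. Identity (a) holds at these points, and 4.2 Proposition carries it to $(\delta,\gamma)$. This proves the claim.

We put $\Pi_\phi=\Pi$. By uniqueness, no other set can occur infinitely often among the $\Pi^{(i)}$. So
$$\Pi_{\phi_i}=\{\pi_i:\pi\in\Pi_\phi\}\quad\text{for all large }i.\tag{5.2}$$
Properties (b) and (d), and the disjointness of the packets, now follow from (K) and (D).

*Exhaustion.* Let $\pi$ be square-integrable, and let $\phi^{(i)}$ be the parameter of $\pi_i$. We bound its ramification by means of (d). The quotient of $L$-values there is a product of at most $\dim G$ factors
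$$\frac{1-\zeta q^{-j}}{1-\zeta q^{-j-1}},\qquad j\in\tfrac12\mathbb Z_{\ge0},$$
and $(\zeta,j)\ne(1,0)$ by discreteness. Here $\zeta$ is the Frobenius value of an unramified character that twists one self-dual constituent $\sigma$ of the parameter into another. The square of that character fixes $\sigma$, so $\zeta^{2\dim\sigma}=1$. The quotient is therefore bounded below in absolute value, in terms of $q$ and $N$ alone.

We have $\deg(\pi_i)=\deg(\pi)$ and $|\mathscr S_{\phi^{(i)}}|\le2^{2N}$. So the conductors $a(\operatorname{Ad}\phi^{(i)})$ are bounded. The adjoint representation of $\mathrm{SO}_{2N+1}(\mathbb C)$ is faithful. Hence there is $u$, independent of $i$, such that $\phi^{(i)}$ is trivial on the $u$-th upper ramification subgroup.

There are only finitely many discrete parameters over $F$ with this property, because there are only finitely many self-dual irreducible representations of $W_F$ of bounded dimension and conductor. So there is one $\phi$ with $\phi^{(i)}=\phi_i$ for infinitely many $i$. By (5.2), $\pi$ lies in $\Pi_\phi$.

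*Jordan blocks.* Let $\pi\in\Pi_\phi$ be cuspidal, and let $\rho$ be self-dual and cuspidal. By (K), we have $s_{\pi_i}(\rho_i)=s_\pi(\rho)$ for large $i$. Using (c) over $F_i$, together with (L) and (5.2), we see that $(\rho,m)\in\operatorname{Jord}(\pi)$ if and only if $\sigma_\rho\otimes\mathrm{St}_m$ occurs in $\phi$. This is (c). ∎

**5.4.** The correspondence extends to all irreducible representations in the usual way. Write a bounded parameter as $\phi=\phi'\oplus\phi''\oplus\phi'^\vee$, with $\phi''$ discrete for a smaller symplectic group. Let $\Pi_\phi$ be the set of irreducible summands of the representations $\tau_{\phi'}\rtimes\pi$, for $\pi\in\Pi_{\phi''}$.

In characteristic zero these are Arthur's tempered packets. They are disjoint, they satisfy (a), and each has as many members as the component group of the centraliser of $\phi$ has characters. By (K) and (L), they again satisfy (5.2), so the argument above gives the same three properties over $F$. They exhaust the tempered dual, since every tempered representation is a summand of one induced from a square-integrable representation. The Langlands classification then gives a surjection, with finite fibres, from the irreducible representations of $G(F)$ onto all its Langlands parameters.

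**5.5.** We finally return to [BHS], whose notation we use. There the hypothesis of characteristic zero enters through three statements:

- the equality $\sum_{(\rho,m)\in\operatorname{Jord}(\pi)}m\dim\sigma_\rho=2N+1$, for $\pi$ cuspidal;
- the description of the transfer of $\pi$ to $\mathrm{GL}_{2N+1}(F)$ by means of $\operatorname{Jord}(\pi)$;
- the description of the packets that contain cuspidal representations.

These are contained in properties (b) and (c) of 5.2 Theorem, the transfer of $\pi\in\Pi_\phi$ being $\tau_\phi$. The proofs of [BHS, 2.6 Corollary, 2.8 Theorem and 7.6 Theorem] therefore apply unchanged, and give the following.

**Corollary.** *Let $F$ be any nonarchimedean local field of odd residual characteristic.*

(i) *The algorithm of* [BHS] *computes the whole inertial Jordan set of every cuspidal representation of $\mathrm{Sp}_{2N}(F)$.*

(ii) *If such a representation has endo-parameter $\sum m_{\boldsymbol\Theta}\boldsymbol\Theta$, then its transfer to $\mathrm{GL}_{2N+1}(F)$ has endo-parameter $\sum m_{\boldsymbol\Theta}\boldsymbol\Theta^2+\boldsymbol\Theta_0$, where $\boldsymbol\Theta_0$ is the trivial endo-class.*

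(iii) *The bijection of* [BHS, 7.6] *between self-dual endo-parameters of degree $2N$ and discrete self-dual wild parameters of dimension $2N+1$ is compatible with the Langlands correspondence.*
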